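\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{Generic closed geodesics, waists, and actions on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C22, 58E10, 37J51, 20F65}
\keywords{Closed geodesic, waist, generic metric, hyperbolic space, topological entropy}

\begin{abstract}
We study the closed geodesics problem on closed manifolds with infinite fundamental group. We show that a $C^\infty$ generic Riemannian metric has infinitely many closed geodesics whenever the fundamental group virtually acts on a Gromov hyperbolic space with a loxodromic element, or has a stably unbounded conjugation-invariant norm. This includes all amalgamated products and HNN extensions, and requires nothing of the homology or the higher homotopy of the manifold. The proof produces exponentially many waists and positive topological entropy, both of which survive $C^0$-small perturbations of the metric.
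\end{abstract}

\maketitle

\section{Introduction}

It is an old conjecture that every closed Riemannian manifold $M$ of dimension at least two has infinitely many closed geodesics. For simply connected manifolds it holds for generic metrics \cite{Rad}, and recent preprints treat all metrics on spheres and on the other compact rank-one symmetric spaces \cite{OAI,CDZ}. When the fundamental group is infinite, even the generic statement is open.

We recall that closed geodesics are geometrically distinct when they have different images; we always count them in this way. A closed geodesic that minimizes the length among nearby closed curves is called a \textbf{waist}. Each non-trivial conjugacy class of $\pi_1(M)$ contains a waist. This proves the conjecture unless $\pi_1(M)$ is covered by the conjugates of finitely many cyclic subgroups. Besides virtually cyclic groups, there are finitely generated groups with this property \cite{Gub}. Whether there are finitely presented ones is a long-standing question, see \cite[Remark~1]{RT2}.

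The results that bypass this question need additional topology. The conjecture holds if $\pi_1(M)$ is infinite abelian \cite{BH} or solvable \cite{Tai}, and for many connected sums \cite{RT1}. It holds generically if two different powers of a non-trivial element are conjugate \cite{BTZ}, or if a higher homotopy group has non-trivial invariants or coinvariants \cite{SZ}. Most recently, Contreras and Mazzucchelli \cite{CM} proved it generically when a finite cover of $M$ has non-zero first Betti number. Our first theorem contains their multiplicity result, and also applies to aspherical manifolds all of whose finite covers have vanishing first Betti number. We consider two conditions on a group $\Gamma$.
\begin{itemize}
\item[(A)] $\Gamma$ acts by isometries on a Gromov hyperbolic space, and some element is loxodromic.
\item[(B)] $\Gamma$ has a conjugation-invariant norm such that $\lim_n\|\alpha^n\|/n>0$ for some $\alpha\in\Gamma$.
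\end{itemize}
In (A) the space need not be proper, and the action need not be proper, acylindrical, or non-elementary. Groups failing (A) are said to have property (NL) \cite{BFG}. Norms as in (B) are called stably unbounded \cite{BIP}.

\begin{thm}\label{t:generic}
Let $M$ be a closed manifold of dimension at least two such that a finite index subgroup of $\pi_1(M)$ satisfies \textup{(A)} or \textup{(B)}. For each $0\leq k\leq\infty$, there is a $C^k$-open and $C^k$-dense set of smooth Riemannian metrics on $M$ that have infinitely many closed geodesics. The same holds within each conformal class. If $\pi_1(M)$ is not virtually cyclic, these closed geodesics can be taken to be waists.
\end{thm}

\begin{cor}\label{c:split}
The conclusion of Theorem~\ref{t:generic} holds if a finite index subgroup of $\pi_1(M)$ is a non-trivial amalgamated product or an HNN extension, over any subgroup, or has an unbounded quasimorphism.
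\end{cor}

Theorem~\ref{t:generic} does not settle the generic problem for all manifolds: it says nothing when every finite index subgroup fails both (A) and (B). Moreover, like the multiplicity result of \cite{CM}, it improves on the count of conjugacy classes only for the exceptional groups described above, which it rules out as a source of counterexamples.

The statement behind Theorem~\ref{t:generic} makes no assumption on the fundamental group, and has content on manifolds as simple as tori. We denote by $\widetilde M$ the universal cover and by $d$ its distance. A \textbf{line} is a unit speed geodesic $\R\to\widetilde M$ that minimizes the length between any two of its points.

\begin{thm}\label{t:robust}
Let $(M,g)$ be a closed Riemannian manifold with a closed geodesic that lifts to a line $\tilde c$. Assume that some deck transformation $\beta$ satisfies $\beta\tilde c(\R)\neq\tilde c(\R)$ and
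\begin{equation}\label{e:opposite}
\inf_{t\geq0}\Big(d\big(\tilde c(-t),\beta\tilde c(t)\big)-2t\Big)>-\infty.
\end{equation}
Then there exist an arbitrarily $C^\infty$-small function $f\geq0$, a constant $\epsilon>0$, and a $C^0$-neighborhood of $(1+f)^2g$ in which every smooth metric has topological entropy at least $\epsilon$, and at least $e^{\epsilon T}$ waists of length at most $T$ for all large $T$.
\end{thm}

Condition~\eqref{e:opposite} holds for every $\beta$ if the closed geodesic is minimal in the sense of Aubry--Mather theory. In that case, \cite[Theorem~A]{CM} provides a nearby metric with a transverse homoclinic, which is a $C^2$-stable property. If $\pi_1(M)$ is not virtually cyclic, Theorem~\ref{t:robust} gives stability in the $C^0$ topology. For the 2-torus, the $C^0$-robustness of the entropy was established in \cite{ADMM}.

The final minimization in our proof is in the spirit of the waist theorem of Asselle and Mazzucchelli \cite[Lemma~2.1]{AM} for Tonelli Lagrangians. At the Ma\~n\'e critical value the action is non-negative, and arcs in the Aubry set close up to long loops of almost zero action. These loops are trapped behind a barrier on which the action is bounded away from zero, and so a minimization yields waists. A geodesic flow has no energy parameter to tune. Here we define the critical value by comparing the length with a translation length provided by (A) or (B), and we use the boundary of a tube as the barrier.

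The alternative in Lemma~\ref{l:critical}, and the conformal factor vanishing along a critical closed geodesic, are taken from the cohomological setting of \cite[Theorem~F]{Man} and \cite{CM}. The argument of \cite{CM} rests on a subsolution of the Hamilton--Jacobi equation on $M$. No such function is available here, and the estimate~\eqref{e:opposite} replaces it. Shadowing chains of minimal heteroclinics by constrained minimizers is a classical technique, see \cite{Mat,BR}.

\subsection*{Organization of the paper}
In Section~\ref{s:critical} we introduce the critical value and derive~\eqref{e:opposite} from (A) or (B). In Section~\ref{s:cycles} we construct an isolated cycle of heteroclinic lines. Section~\ref{s:mult} contains the proofs of the statements above.

\section{Critical closed geodesics}\label{s:critical}

Let $\Gamma$ be a group satisfying (A) or (B). In case (A) we fix a point $o$ of the hyperbolic space $Y$ and write $|\alpha|:=d_Y(o,\alpha o)$. In case (B) we write $|\alpha|:=\|\alpha\|$. In both cases the function
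\[
\tau:\Gamma\to[0,\infty),\qquad \tau(\alpha):=\lim_{n\to\infty}\frac{|\alpha^n|}{n}=\inf_{n\geq1}\frac{|\alpha^n|}{n}
\]
is invariant under conjugation, does not vanish identically, and satisfies $\tau(\alpha^n)=n\tau(\alpha)$ for all $n\geq1$.

\begin{lem}\label{l:group}
Let $\alpha\in\Gamma$ be such that $\tau(\alpha)>0$, and let $H\subset\Gamma$ be a subgroup of index at least three. There exist $\beta\in\Gamma\setminus H$ and $b\geq0$ such that
\[
\tau(\alpha^n\beta\alpha^n)\geq 2n\,\tau(\alpha)-b,\qquad\forall n\geq1.
\]
\end{lem}

\begin{proof}
In case (B) any $\beta$ will do. Indeed, $(\gamma\beta)^n$ is the product of $n$ conjugates of $\beta$ with $\gamma^n$, so that $\tau(\gamma\beta)\geq\tau(\gamma)-\|\beta\|$ for all $\gamma\in\Gamma$. We apply this to $\gamma=\alpha^{2n}$.

In case (A), let $\delta$ be such that the Gromov product satisfies
\[
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta,\qquad\forall x,y,z,w\in Y.
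\]
We first recall the standard estimate
\begin{equation}\label{e:chain}
\tau(\gamma)\geq|\gamma|-2(\gamma o\,|\,\gamma^{-1}o)_o-2\delta,\qquad\forall\gamma\in\Gamma.
\end{equation}
To prove it, set $p:=(\gamma o|\gamma^{-1}o)_o$ and $x_n:=\gamma^no$. We can assume that $|\gamma|>2p+2\delta$. If $(x_0|x_n)_{x_{n-1}}\leq p+\delta$, then
\[
(x_0|x_{n-1})_{x_n}=|\gamma|-(x_0|x_n)_{x_{n-1}}>p+\delta.
\]
Since $(x_{n-1}|x_{n+1})_{x_n}=p$, hyperbolicity gives $(x_0|x_{n+1})_{x_n}\leq p+\delta$. By induction this holds for all $n$. Hence $|\gamma^{n+1}|\geq|\gamma^n|+|\gamma|-2p-2\delta$, which implies~\eqref{e:chain}.

Let $\alpha^+\neq\alpha^-$ be the limits of $\alpha^no$ and $\alpha^{-n}o$ in the Gromov boundary. Choose $\beta_1,\beta_2$ in two distinct non-trivial left cosets of $H$. The elements $\beta_1$, $\beta_2$, $\beta_1^{-1}\beta_2$ lie outside $H$. If the first two send $\alpha^+$ to $\alpha^-$, the third fixes $\alpha^+$. Thus one of them, which we call $\beta$, satisfies $\beta\alpha^+\neq\alpha^-$.

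The products $(\alpha^{-n}o\,|\,\beta\alpha^no)_o$ are then bounded. Setting $\gamma_n:=\alpha^n\beta\alpha^n$, we obtain
\[
|\gamma_n|=d_Y(\alpha^{-n}o,\beta\alpha^no)\geq2|\alpha^n|-O(1).
\]
Consequently $(\gamma_no\,|\,\alpha^no)_o$ and $(\gamma_n^{-1}o\,|\,\alpha^{-n}o)_o$ are at least $|\alpha^n|-O(1)$, and diverge. Since $(\alpha^no\,|\,\alpha^{-n}o)_o$ is bounded, so is $(\gamma_no\,|\,\gamma_n^{-1}o)_o$. The lemma follows from~\eqref{e:chain} and $|\alpha^n|\geq n\tau(\alpha)$.
\end{proof}

Now let $(M,g)$ be a closed Riemannian manifold, and $\Gamma$ a finite index subgroup of its deck group satisfying (A) or (B). For $\alpha\in\Gamma$, the quantity $\ell(\alpha):=\min_x d(x,\alpha x)$ is the minimal length in the corresponding free homotopy class of the finite cover $\widetilde M/\Gamma$. We define the critical value
\[
\lambda:=\inf\big\{\ell(\alpha)/\tau(\alpha)\ \big|\ \alpha\in\Gamma,\ \tau(\alpha)>0\big\}.
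\]
It is the largest number for which the action $\ell-\lambda\tau$ is non-negative. In particular
\begin{equation}\label{e:nonneg}
d(x,\alpha x)\geq\lambda\,\tau(\alpha),\qquad\forall x\in\widetilde M,\ \alpha\in\Gamma.
\end{equation}

\begin{lem}\label{l:critical}
Assume that $\pi_1(M)$ is not virtually cyclic. Then either $g$ has infinitely many waists, or it satisfies the assumptions of Theorem~\ref{t:robust}.
\end{lem}

\begin{proof}
The shortest closed curve in the class of an element $\alpha$ with $\tau(\alpha)>0$ is an iterate of a prime closed geodesic of $\widetilde M/\Gamma$. This prime geodesic is a waist, and it determines the ratio $\ell(\alpha)/\tau(\alpha)$. If the infimum $\lambda$ is not attained, the ratio takes infinitely many values. Hence $\widetilde M/\Gamma$ has infinitely many waists, and they project to infinitely many waists of $M$.

Assume instead that $\ell:=\ell(\alpha)=\lambda\tau(\alpha)$ for some $\alpha$ with $\tau(\alpha)>0$. The shortest closed curve in the class of $\alpha$ lifts to a unit speed geodesic $\tilde c$ with $\alpha\tilde c(t)=\tilde c(t+\ell)$. By~\eqref{e:nonneg} we have $d(\tilde c(0),\tilde c(n\ell))\geq n\ell$ for all $n\geq1$, so that $\tilde c$ is a line. The stabilizer $H\subset\Gamma$ of $\tilde c(\R)$ acts freely and properly on it. Hence $H$ is cyclic, and has infinite index in $\Gamma$. With $\beta$ given by Lemma~\ref{l:group}, we find
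\[
d\big(\tilde c(-n\ell),\beta\tilde c(n\ell)\big)=d\big(\tilde c(0),\alpha^n\beta\alpha^n\tilde c(0)\big)\geq\lambda\,\tau(\alpha^n\beta\alpha^n)\geq2n\ell-\lambda b.
\]
The expression in~\eqref{e:opposite} is non-increasing in $t$ by the triangle inequality, and so it is bounded from below.
\end{proof}

\section{Cycles of heteroclinic lines}\label{s:cycles}

Throughout this section we work under the assumptions of Theorem~\ref{t:robust}. We denote by $c$ the closed geodesic, by $C\subset M$ its image, and by $\widetilde C\subset\widetilde M$ the preimage of $C$. The curve $c$ may have self-intersections. By a \emph{lift of $c$} we mean a deck translate of $\tilde c$, with either orientation.

For a function $f\geq0$ on $M$, we write $\ell_f$ and $d_f$ for the length and the distance of the metric $g_f:=(1+f)^2g$ on $\widetilde M$. Thus
\[
\ell_f(\gamma)=\ell_0(\gamma)+\textstyle\int_\gamma f,
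\]
where the integral is taken with respect to the $g$-arclength. A line of $g$ along which $f$ vanishes is a line of $g_f$. The symbol $\dist$ always refers to $g$.

\subsection{Lines asymptotic to the closed geodesic}
We fix an arbitrarily $C^\infty$-small function $\phi:M\to[0,\frac12]$ whose zero set is exactly $C$. The lifts of $c$ are lines of $g_\phi$, and $d_\phi=d_0$ on each of them.

\begin{lem}\label{l:asymptotic}
Every line $\eta$ of $g_\phi$ with $\int_\eta\phi<\infty$ is asymptotic to a lift of $c$ at each of its ends. Moreover, there exists $\rho>0$ such that, if such a line satisfies $\dist(\eta(s),\widetilde C)\leq\rho$ for all $s$, then it is a lift of $c$.
\end{lem}

\begin{proof}
Since the integral is finite, $\phi(\eta(s))\to0$ as $|s|\to\infty$. The only orbits of the geodesic flow of $g_\phi$ that lie over $C$ are the two periodic orbits given by $c$ and its reverse. The $\alpha$-limit and the $\omega$-limit of the projection of $\eta$ are connected, so each of them is one of these two orbits. This proves the first claim.

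By compactness, if $\rho$ is small, a geodesic that remains within distance $\rho$ of $C$ remains $C^1$-close to one of the two periodic orbits. A line $\eta$ as in the second claim is therefore asymptotic to the same lift of $c$ at both ends. Since $d_\phi=d_0$ on this lift, as $s\to\infty$ we have
\[
\ell_\phi(\eta|_{[-s,s]})=d_\phi(\eta(-s),\eta(s))\leq d_0(\eta(-s),\eta(s))+o(1)\leq\ell_0(\eta|_{[-s,s]})+o(1).
\]
Hence $\int_\eta\phi=0$, and $\eta$ is a lift of $c$.
\end{proof}

\subsection{Existence of a cycle}
The next lemma is the only place where~\eqref{e:opposite} is used.

\begin{lem}\label{l:cycle}
There exist $q\geq1$, oriented closed geodesics $c_0,\dots,c_q$, each equal to $c$ or to its reverse and with $c_0=c_q$, and lines $\zeta_1,\dots,\zeta_q$ of $g_\phi$ with the following properties. The projection of $\zeta_j$ is backward asymptotic to $c_{j-1}$ and forward asymptotic to $c_j$, and $\dist(\zeta_j(0),\widetilde C)\geq\rho$.
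\end{lem}

\begin{proof}
The function $e(t):=d_\phi(\tilde c(-t),\beta\tilde c(t))-2t$ is non-increasing. Since $d_\phi\geq d_0$, it is bounded from below by~\eqref{e:opposite}. Let $e_\infty$ be its limit. For each integer $k\geq1$, let $\gamma_k:\R\to\widetilde M$ be the concatenation of $\tilde c|_{(-\infty,-k]}$, of a $g_\phi$-minimizing geodesic from $\tilde c(-k)$ to $\beta\tilde c(k)$, and of $\beta\tilde c|_{[k,\infty)}$, parametrized by $g_\phi$-arclength.

For $t\geq k$, the portion of $\gamma_k$ from $\tilde c(-t)$ to $\beta\tilde c(t)$ has length $2t+e(k)$. Therefore the length of any subarc of $\gamma_k$ exceeds the distance between its endpoints by at most $e(k)-e_\infty$, which tends to zero. Moreover, by~\eqref{e:opposite}, there is a constant $B$ such that
\[
\int_{\gamma_k}\phi\leq2k+e(k)-d_0\big(\tilde c(-k),\beta\tilde c(k)\big)\leq B,\qquad\forall k\geq1.
\]
Consequently, for any sequence of times $s_k$, the curves $\gamma_k(s_k+\cdot)$ subconverge locally uniformly, up to deck transformations, to a line $\eta$ of $g_\phi$ with $\int_\eta\phi\leq B$.

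Let $E_k$ be the set of times at which $\dist(\gamma_k,\widetilde C)\geq\rho$. Each such time contributes a definite amount to the integral of $\phi$. Hence $E_k$ is covered by a number of unit intervals that is bounded independently of $k$. After passing to a subsequence, we find $q\geq0$ and times $s_k^1<\dots<s_k^q$ in $E_k$ such that $s_k^{j+1}-s_k^j\to\infty$, and such that $E_k$ stays within a bounded distance of these times. We can also assume that $\gamma_k(s_k^j+\cdot)$ converges, up to deck transformations, to a line $\zeta_j$. By Lemma~\ref{l:asymptotic}, $\zeta_j$ is asymptotic to a lift of $c$ at each end.

If $|s_k-s_k^j|\to\infty$ for all $j$, any limit of $\gamma_k(s_k+\cdot)$ stays within distance $\rho$ of $\widetilde C$, and is thus a lift of $c$ by Lemma~\ref{l:asymptotic}. It follows that, for $R$ and $k$ large, every subarc of $\gamma_k$ of unit length lying outside the intervals $[s_k^j-R,s_k^j+R]$ is as close as we wish to an arc of an oriented lift of $c$. Two oriented lifts that are sufficiently close along an arc of length $1/2$ coincide. Therefore $\gamma_k$ follows a single oriented lift on each component of the complement of these intervals.

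The first of these lifts is $\tilde c$, and the last one is $\beta\tilde c$. They are distinct, and so $q\geq1$. The projections of the successive lifts are the required $c_0,\dots,c_q$.
\end{proof}

\subsection{Isolation of the cycle}
Let $Z\subset M$ be the union of $C$ and of the projections of $\zeta_1,\dots,\zeta_q$. It is a closed set. We fix an arbitrarily $C^\infty$-small function $\psi:M\to[0,\frac12]$ whose zero set is exactly $Z$, and we set
\[
f:=\phi+\psi.
\]
Let $\LL$ be the countable family of all deck translates of $\tilde c,\zeta_1,\dots,\zeta_q$. Its members are lines of both $g_\phi$ and $g_f$.

For $\zeta\in\LL$, let $N(\zeta)$ be the closed tube of radius $r$ around $\zeta$ with respect to $g_f$. We choose $r\in(0,\rho/4)$ small enough that the following conditions hold.
\begin{itemize}
\item[(i)] The normal exponential map identifies each $N(\zeta)$ with a disk bundle over $\zeta$, whose projection is $\frac32$-Lipschitz.
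\item[(ii)] There is a point $p\in C$ such that the ball of radius $4r$ around any lift of $p$ meets only one lift of $c$, up to orientation.
\item[(iii)] No tube $N(\zeta)$ contains a line of $\LL$ whose image differs from that of $\zeta$.
\end{itemize}
Condition (i) can be achieved because lines are isometrically embedded, and (ii) by taking for $p$ a point that is not a self-intersection of $c$.

As for (iii), a line contained in $N(\zeta)$ crosses all the fibers. If $\zeta$ is a lift of $c$, the other lifts are excluded by (ii), and the translates of the $\zeta_j$ are excluded because $r<\rho$. If $\zeta=\zeta_j$, we use that the family $\LL$ is locally finite outside $\widetilde C$. Hence some point of $\zeta_j$ has a neighborhood that meets no line of $\LL$ with a different image, and for $r$ small this neighborhood contains a fiber.

\begin{lem}\label{l:isolated}
Let $\zeta\in\LL$, and let $\gamma:\R\to N(\zeta)$ be a curve of unit $g_f$-speed. Assume that every compact subarc of $\gamma$ minimizes $\ell_f$ among the curves in $N(\zeta)$ with the same endpoints. Then $\gamma$ has the same image as $\zeta$.
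\end{lem}

\begin{proof}
Let $x(s)$ be the projection of $\gamma(s)$ to $\zeta$, and $a(s)\leq r$ the $g_f$-distance between these two points. We compare $\gamma$ with the path that goes along a fiber, then along $\zeta$, and then along another fiber. For all $s<s'$ we obtain
\begin{equation}\label{e:compare}
\ell_f(\gamma|_{[s,s']})\leq d_\phi(x(s),x(s'))+a(s)+a(s').
\end{equation}
In particular $\gamma$ runs from one end of the tube to the other.

At each end, $\zeta$ is asymptotic to a lift of $c$. Hence, if $s$ and $s'$ have the same sign and large absolute value, we have $d_\phi(x(s),x(s'))\leq d_0(x(s),x(s'))+1$. We also have $\ell_0(\gamma|_{[s,s']})\geq d_0(x(s),x(s'))-2r$. By~\eqref{e:compare}, the integral of $\phi$ along $\gamma|_{[s,s']}$ is at most $1+4r$. We infer that $\int_\gamma\phi<\infty$, and so $\dist(\gamma(s),\widetilde C)\to0$ as $|s|\to\infty$.

Far out at each end, $\zeta$ passes arbitrarily close to lifts of $p$ lying on the asymptotic lift of $c$, and $\gamma$ crosses the corresponding fibers. By (ii), at these crossings $\gamma$ approaches that very lift of $c$. Therefore $a(s_k)\to0$ and $a(s_k')\to0$ for suitable sequences $s_k\to-\infty$ and $s_k'\to\infty$.

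Set $\gamma_k:=\gamma|_{[s_k,s_k']}$. By~\eqref{e:compare} and the triangle inequality,
\[
\Big(\ell_\phi(\gamma_k)-d_\phi\big(\gamma(s_k),\gamma(s_k')\big)\Big)+\int_{\gamma_k}\psi\leq2a(s_k)+2a(s_k')\longrightarrow0.
\]
Both summands on the left are non-negative, and do not decrease when the interval is enlarged. Hence they vanish on every interval. This means that $\gamma$ is a line of $g_\phi$ contained in the union of the lines of $\LL$. Two lines with different images share at most one point, and $\LL$ is countable. Thus $\gamma$ has the same image as a member of $\LL$, and we conclude by (iii).
\end{proof}

\section{Multiplicity results}\label{s:mult}

\begin{proof}[Proof of Theorem~\ref{t:robust}]
We keep the notation of Section~\ref{s:cycles}, and begin by closing up the cycle into long loops. Let $K$ be a large number. We bend the first and the last unit portion of the projection of $\zeta_j|_{[-K,K]}$, by means of a fixed cutoff function, so that the resulting arc starts along $c_{j-1}$ and ends along $c_j$. This modification tends to zero in $C^\infty$ as $K\to\infty$. We call the projection of $\zeta_j(0)$ the \emph{center} of the arc.

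Let $m$ be a positive multiple of $q$, and let $w=(w_1,\dots,w_m)\in\{0,1\}^m$ be a word. We define a smooth closed curve $\sigma_w$ in $M$ by running through the bent arcs in cyclic order $m/q$ times. After the $i$-th arc we insert an arc of the appropriate $c_j$, of length $20Kw_i+O(1)$. Here and below, $O(1)$ denotes a quantity bounded independently of $K$, $m$ and $w$. Along $\sigma_w$, consecutive centers are at $g_f$-distance
\begin{equation}\label{e:gaps}
2K+20Kw_i+O(1).
\end{equation}
As $K\to\infty$, any sequence of pointed lifts of such curves subconverges in $C^\infty_{\mathrm{loc}}$, up to deck transformations, to a line of $\LL$.

Let $N_w$ be the closed normal disk bundle of radius $r$ of $\sigma_w$ with respect to $g_f$. For $K$ large, the normal exponential map $N_w\to M$ is an immersion. Given a smooth metric $h$ on $M$, we pull it back to $N_w$, and we choose a closed curve $\gamma_w$ of minimal $h$-length among those in $N_w$ that are homotopic to the zero section. We parametrize it with unit $h$-speed. In the universal cover of $N_w$, every subarc of $\gamma_w$ spanning at most one period minimizes the length between its endpoints.

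We claim that $\gamma_w$ does not touch $\partial N_w$, for any word $w$, provided $K$ is large and $h$ is $C^0$-close to $g_f$. Otherwise there are sequences $K_k\to\infty$ and $h_k\to g_f$, and corresponding minimizers that lie on the boundary at time zero. Their periods diverge. Along a subsequence, the universal covers of the tubes, pointed at these boundary points, converge to $N(\zeta)$ for some $\zeta\in\LL$, and the metrics converge locally uniformly to $g_f$. By the Arzel\`a--Ascoli theorem, the minimizers subconverge to a curve $\gamma:\R\to N(\zeta)$ with $\gamma(0)\in\partial N(\zeta)$. The intrinsic distances of the tubes converge as well, so $\gamma$ has unit speed and minimizes $\ell_f$ within $N(\zeta)$. This contradicts Lemma~\ref{l:isolated}.

By the claim, $\gamma_w$ projects to a waist of $h$, which we denote by the same symbol. The underlying prime closed geodesic is a waist too.

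It remains to tell these waists apart. Let $\theta$ be the $g_f$-arclength coordinate of $\sigma_w$, seen as a function on the universal cover of $N_w$. By (i), for $K$ large and $h$ close to $g_f$, the function $\theta$ is $2$-Lipschitz with respect to $h$. By minimality, a subarc of $\gamma_w$ spanning at most one period has length at most $2(|\Delta\theta|+2r)$, where $\Delta\theta$ is the increment of $\theta$ along it. Since $\theta$ increases over a full period, we obtain
\begin{equation}\label{e:speed}
\tfrac12(s'-s)-O(1)\leq\theta(\gamma_w(s'))-\theta(\gamma_w(s))\leq2(s'-s)
\end{equation}
whenever $s'-s$ is non-negative and at most one period. The length of $\gamma_w$ is at most $50Km$.

Let $U:=\{x\in M\ |\ \dist(x,C)<\rho/2\}$. The fibers of $N_w$ over the centers are at distance at least $3\rho/4$ from $C$. On the other hand, there is a constant $R$, independent of $K$, such that the fibers farther than $R$ from all centers are mapped into $U$. By~\eqref{e:gaps} and~\eqref{e:speed}, the times at which $\gamma_w$ lies outside $U$ form exactly $m$ clusters in each period, of diameter $O(1)$. The time elapsed from the $i$-th cluster to the next one is
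\[
\begin{cases}
\text{between }K-O(1)\text{ and }4K+O(1),&\text{if }w_i=0,\\
\text{at least }11K-O(1),&\text{if }w_i=1.
\end{cases}
\]
We now fix $K$ large compared with all the terms $O(1)$, together with a $C^0$-neighborhood of $g_f$ in which the above holds.

If two words of length $m$ give waists with the same image, these waists are iterates of the same prime closed geodesic, up to orientation. They have the same number of clusters, and so they are the same iterate. Hence the two words agree up to cyclic rotation and reversal. It follows that $h$ has at least $2^m/(2m)$ geometrically distinct waists of length at most $50Km$, for every multiple $m$ of $q$. This is the required growth.

Finally, let each $\gamma_w$ start on the fiber over its first center. Assume that $\gamma_w$ and $\gamma_{w'}$, for two words of length $m$, stay within distance $\rho/4$ of each other during the time interval $[0,50Km]$. Whenever one of them crosses a fiber over a center, the other one is outside $U$. Their clusters therefore occur at the same times up to $O(1)$, and $w=w'$. We have thus found $2^m$ orbits that are separated within time $50Km$, at a scale independent of $m$. The topological entropy of $h$ is at least $(\log2)/(50K)$.
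\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
Conditions (A) and (B) force $\pi_1(M)$ to be infinite. If it is virtually cyclic, a finite cover of $M$ has fundamental group $\Z$. Bangert and Hingston \cite{BH} proved that every closed Riemannian manifold of dimension at least two with fundamental group $\Z$ has infinitely many closed geodesics. In this case the conclusion holds for all metrics.

Otherwise, let $\WW$ be the set of metrics with infinitely many waists, and let $\mathcal O$ be a non-empty $C^k$-open set of metrics. We must show that $\mathcal O$ meets the $C^k$-interior of $\WW$. This is clear if $\mathcal O\subset\WW$. If instead there is $g\in\mathcal O\setminus\WW$, Lemma~\ref{l:critical} shows that Theorem~\ref{t:robust} applies to $g$. It provides a metric $(1+f)^2g\in\mathcal O$ that has a $C^0$-neighborhood contained in $\WW$. Since the perturbation is conformal, the same argument works within a conformal class.
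\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:split}]
Let $\Gamma$ be the finite index subgroup, which is finitely generated. If $\Gamma$ is a non-trivial amalgamated product or an HNN extension, it acts on its Bass--Serre tree without a global fixed point. Some element then acts as a translation along an axis \cite[\S I.6.5]{Ser}, and (A) holds.

If $\Gamma$ has an unbounded quasimorphism, its homogenization $\mu$ is non-zero and invariant under conjugation. Let $\|\cdot\|$ be the word norm with respect to the set of all conjugates of a finite symmetric generating set. Then $|\mu|$ is bounded by a constant multiple of $\|\cdot\|$, and (B) holds for any $\alpha$ with $\mu(\alpha)\neq0$.
\end{proof}

\begin{thebibliography}{ADMM22}

\bibitem[ADMM22]{ADMM} M.~R.~R. Alves, L.~Dahinden, M.~Meiwes, and L.~Merlin, \emph{$C^0$-robustness of topological entropy for geodesic flows}, J. Fixed Point Theory Appl. \textbf{24} (2022).

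\bibitem[AM20]{AM} L.~Asselle and M.~Mazzucchelli, \emph{Waist theorems for Tonelli systems in higher dimensions}, Manuscripta Math. \textbf{163} (2020), 185--199.

\bibitem[BFG22]{BFG} S.~H. Balasubramanya, F.~Fournier-Facio, and A.~Genevois, \emph{Property (NL) for group actions on hyperbolic spaces}, with an appendix by A.~Sisto, preprint, 2022.

\bibitem[BH84]{BH} V.~Bangert and N.~Hingston, \emph{Closed geodesics on manifolds with infinite abelian fundamental group}, J. Differential Geom. \textbf{19} (1984), 277--282.

\bibitem[BIP08]{BIP} D.~Burago, S.~Ivanov, and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008), 221--250.

\bibitem[BR99]{BR} S.~V. Bolotin and P.~H. Rabinowitz, \emph{Minimal heteroclinic geodesics for the $n$-torus}, Calc. Var. Partial Differential Equations \textbf{9} (1999), 125--139.

\bibitem[BTZ81]{BTZ} W.~Ballmann, G.~Thorbergsson, and W.~Ziller, \emph{Closed geodesics and the fundamental group}, Duke Math. J. \textbf{48} (1981), 585--588.

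\bibitem[CDZ26]{CDZ} Z.~Chen, S.~Deng, and H.~Zhang, \emph{Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces}, arXiv:2610.21054.

\bibitem[CM24]{CM} G.~Contreras and M.~Mazzucchelli, \emph{Closed geodesics and the first Betti number}, arXiv:2407.02995.

\bibitem[Gub86]{Gub} V.~S. Guba, \emph{A finitely generated complete group}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{50} (1986), 883--924.

\bibitem[Ma\~n96]{Man} R.~Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity \textbf{9} (1996), 273--310.

\bibitem[Mat93]{Mat} J.~N. Mather, \emph{Variational construction of connecting orbits}, Ann. Inst. Fourier \textbf{43} (1993), 1349--1386.

\bibitem[Ope26]{OAI} OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian sphere}, preprint, github.com/openai/math, 2026.

\bibitem[Rad89]{Rad} H.-B. Rademacher, \emph{On the average indices of closed geodesics}, J. Differential Geom. \textbf{29} (1989), 65--83.

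\bibitem[RT22a]{RT1} H.-B. Rademacher and I.~A. Taimanov, \emph{Closed geodesics on connected sums and 3-manifolds}, J. Differential Geom. \textbf{120} (2022), 557--573.

\bibitem[RT22b]{RT2} H.-B. Rademacher and I.~A. Taimanov, \emph{The second closed geodesic, the fundamental group, and generic Finsler metrics}, Math. Z. \textbf{302} (2022); arXiv:2011.01909.

\bibitem[Ser80]{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[SZ23]{SZ} E.~Shelukhin and J.~Zhang, \emph{Remark on non-contractible closed geodesics and homotopy groups}, arXiv:2307.13877.

\bibitem[Tai85]{Tai} I.~A. Taimanov, \emph{Closed geodesics on non-simply-connected manifolds}, Russian Math. Surveys \textbf{40} (1985), no.~6, 143--144.

\end{thebibliography}

\end{document}
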